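\documentclass{amsart}
\usepackage{amssymb}
\newcommand\OO{\mathcal O}
\newcommand\E{\mathbf E}
\newcommand\Z{\mathbf Z}
\newcommand\Q{\mathbf Q}
\newcommand\R{\mathbf R}
\newcommand\N{\mathrm N}
\newcommand\pp{\mathfrak p}
\newcommand\qq{\mathfrak q}
\newcommand\dd{\mathfrak d}
\newcommand\ff{\mathbf f}
\newcommand\gb{\mathbf g}
\newcommand\one{\mathbf 1}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The twin prime conjecture holds in a quartic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the twin prime conjecture in the ring of integers $\OO$ of the totally real quartic field of discriminant $725$. More precisely, for every non-zero $h\in\OO$ there are $\gg X/\log^2X$ elements $\pi\in\OO$ for which the norms of $\pi$ and $\pi+h$ are both, up to sign, rational primes not exceeding $X$. The same holds in every number field of unit rank at least three that contains nine integers whose differences are units, under a divisibility condition on $h$ at primes of norm $9$. The main ingredients are a transference inequality that needs only $\log^3X$ shifts, a sieve majorant with an explicit constant, and Hoffman's eigenvalue bound.
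\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 2013, Zhang \cite{zhang} proved that infinitely many pairs of primes lie within a bounded distance of each other. Soon afterwards Maynard \cite{maynard}, and independently Tao, found a simpler and stronger sieve. Neither method can prescribe the difference of the two primes.

The twin prime conjecture makes sense in the ring of integers $\OO$ of any number field $K$. Call $\pi\in\OO$ \emph{prime} if it generates a non-zero prime ideal. One expects that $\pi$ and $\pi+h$ are infinitely often both prime, unless a prime ideal of norm $2$ prevents this; see \cite{gross}. Castillo, Hall, Lemke Oliver, Pollack and Thompson extended the bounded gaps theorem to this setting. A tuple is \emph{admissible} if it misses a residue class modulo every prime ideal.

\begin{theorem}[Bounded gaps in number fields \cite{castillo}]\label{gaps}
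There is an integer $k=k(K)$ such that, for every admissible tuple $h_1,\dots,h_k\in\OO$, at least two of $x+h_1,\dots,x+h_k$ are prime for infinitely many $x\in\OO$.
\end{theorem}

More is known for polynomials over finite fields. Hall \cite{hall} obtained twin primes with a constant difference, and Sawin and Shusterman \cite{ss} treated every difference over suitable large fields. An argument of Entin, recorded in \cite{castillo}, deduces twin primes from bounded gaps by using a tuple whose differences are non-zero constants, and then dividing by the constant that occurs.

The analogous tuples in number fields were introduced by Lenstra \cite{lenstra}: a subset of $\OO$ is \emph{exceptional} if the difference of any two distinct members is a unit. Entin's argument carries over to fields with an exceptional set of more than $k(K)$ elements. But even over $\Z$ the sieve needs several dozen shifts \cite{polymath}. An exceptional set injects into every residue field, so in a quartic field it has at most $2^4$ elements. We know of no earlier proof of the twin prime conjecture in a field of such small degree.

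In this paper we show that nine elements suffice when there are enough units.

\begin{theorem}[Prime pairs with a given difference]\label{main}
Let $K$ be a number field of unit rank at least $3$ whose ring of integers $\OO$ contains an exceptional set of nine elements. Let $h\in\OO$ be non-zero and divisible by all prime ideals of norm $9$, if there are any. Then for all sufficiently large $X$ there are
$$\gg_{K,h}\frac X{\log^2X}$$
elements $\pi\in\OO$ such that $|\N\pi|$ and $|\N(\pi+h)|$ are rational primes not exceeding $X$.
\end{theorem}

\begin{corollary}[Twin prime, de Polignac and Goldbach statements]\label{cor}
Let $K$ be the totally real quartic field $\Q(\alpha)$, where
$$\alpha^4-\alpha^3-3\alpha^2+\alpha+1=0,$$
or any number field containing it, or the field of $p$-th roots of unity for a prime $p\ge11$. Then $\OO$ contains infinitely many twin primes $\pi,\pi+2$. More generally, every non-zero $h\in\OO$ is a difference of two primes, and a sum of two primes, in infinitely many ways.
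\end{corollary}

The hypotheses of Theorem \ref{main} for these fields are checked in Appendix \ref{exc-sec}.

\begin{remark}
The theorem says nothing about $\Z$, or about quadratic or cubic fields, whose unit rank is at most $2$. It gives no asymptotic formula. The statement about sums comes from writing $h=(\pi+h)+(-\pi)$, so the summands are not required to be totally positive.
\end{remark}

The proof starts from the observation that two primes differing by $h$ times a unit give, after division by that unit, two primes differing by $h$. So we look for an edge in the graph joining elements of a box of volume $X$ whose difference is $h$ times a unit. This graph has degree at least of order $\log^3X$, and the exceptional set covers it by cliques of size nine. A set with no edge therefore has density at most $1/9$. The primes have density zero, but their density relative to a suitable sieve weight is a little below $1/8$. We show that the bound $1/9$ remains valid relative to that weight.

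This is a transference argument in the sense of Green and Tao \cite{gt}. Transference with polylogarithmically many shifts is due to Tao and Ziegler \cite{tz-narrow} and was sharpened by Shao \cite{shao,shao2}; there the shifts fill an interval. Richter and Ter\"av\"ainen \cite{rt} recently averaged over a multiplicative family of polylogarithmic size to find patterns in the shifted primes.

Two difficulties are particular to our problem. We have only $\log^3X$ shifts, and we cannot afford an unspecified constant in the relative density. We deal with both by avoiding the dense model theorem and working with the spectral measure of the primes. We use the densification idea of Conlon, Fox and Zhao \cite{cfz} twice, with two different sieve weights. The first weight has a good constant, but we can only control its correlations on $4$-cycles. The second has a poor constant and is controlled on $6$-cycles; the use of longer cycles to reduce the number of shifts is as in \cite{shao2}. The second weight shows that the spectrum near zero makes no contribution, and the first bounds the mass of the remaining spectrum. Hoffman's bound \cite{hoffman} then completes the proof.

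\section{Notation and initial reductions}\label{not-sec}

Fix $K$ and $h$ as in Theorem \ref{main}, and an exceptional set $\omega_1,\dots,\omega_9$. Let $n=[K:\Q]$. Fix a $\Z$-basis of $\OO$, and write $|x|$ for the largest absolute value of a coordinate of $x$. Implied constants may depend on all these data. The letters $\pp,\qq$ denote prime ideals, and $\E$ denotes an average over a finite set.

There are two large parameters, $w$ and $M$. Let $W$ be the product of the rational primes up to $w$. We take $w$ large enough that $\log w\ge100$ and that every prime ideal dividing $h$ divides $W$. The integer $M$ is a multiple of $W$, and is large in terms of $w$. \emph{The notation $o(1)$ refers to $M\to\infty$ with $w$ fixed. Implied constants are independent of $w$ unless it appears as a subscript.} Put
$$X:=M^n,\qquad L:=\log X,\qquad G:=\OO/M\OO.$$
We identify $G$ with the box of elements of $\OO$ whose coordinates lie in $[0,M)$. Let $B\subset G$ consist of the elements coprime to $W$. Functions on $B$ are extended by zero, and $\|\cdot\|_q$ is the $L^q$ norm for the uniform probability measure on $G$.

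\subsection{The primes}
Let $\zeta_W(s):=\prod_{\pp\nmid W}(1-\N\pp^{-s})^{-1}$, and let $r_W$ be its residue at $s=1$. Let $P$ be the set of $y$ in the box for which $|\N y|$ is a rational prime exceeding $X^{1/2}$. By Theorem \ref{pnt}, $P$ has density $(1+o(1))/(r_WL)$ in each reduced residue class modulo $W$. Define $f:G\to[0,\infty)$ on each such class to be the multiple of $1_P$ with mean exactly $1$, and put $f=0$ outside $B$. Then
\begin{equation}\label{fsize}
f=(1+o(1))\,r_WL\,1_P.
\end{equation}

\subsection{The shifts}
Fix a prime ideal $\qq\nmid h$, and multiplicatively independent units $\varepsilon_1,\varepsilon_2,\varepsilon_3$ congruent to $1$ modulo $\qq$. Set
$$U:=\{\varepsilon_1^{n_1}\varepsilon_2^{n_2}\varepsilon_3^{n_3}:1\le n_1,n_2,n_3\le cL\},$$
where the constant $c>0$ is small enough that $|u|\le M^{1/2}$ for all $u\in U$. Thus
\begin{equation}\label{usize}
|U|\asymp L^3.
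\end{equation}
Write $a_{ij}:=h(\omega_j-\omega_i)$. For $i\neq j$ this is $h$ times a unit.

For $(x,u)\in G\times U$ put $x_i:=x+h\omega_iu$. Let $\Omega$ be the set of pairs $(x,u)$ with $x_1,\dots,x_9\in B$. The $\omega_i$ are distinct modulo every $\pp$, so $\N\pp\ge9$ always, and $\N\pp>9$ when $\pp\nmid h$. For each $u$, the proportion of $x$ with $(x,u)\in\Omega$ is therefore
\begin{equation}\label{kappa}
\kappa:=\prod_{\pp\mid h}\Bigl(1-\frac1{\N\pp}\Bigr)\prod_{\pp\mid W,\ \pp\nmid h}\Bigl(1-\frac9{\N\pp}\Bigr)\ge(\log w)^{-O(1)}.
\end{equation}

We shall prove the following form of the main theorem.

\begin{theorem}[Weighted count of prime pairs]\label{quant}
If $w$ is sufficiently large, then
$$\liminf_{M\to\infty}\ \sum_{i\ne j}\E_{(x,u)\in\Omega}f(x_i)f(x_j)\ge\frac12.$$
\end{theorem}

To deduce Theorem \ref{main}, fix such a $w$. By \eqref{fsize} there are $\gg_wX|U|/L^2$ quadruples $(x,u,i,j)$ with $i\neq j$ and $x_i,x_j\in P$. Discard the $O(X|U|M^{-1/2})$ quadruples in which some $x+h\omega_lu$ leaves the box. For the others, $x_j-x_i=h\eta$ holds in $\OO$, where $\eta=(\omega_j-\omega_i)u$ is a unit. Put $\pi:=x_i/\eta$. Then $\pi+h=x_j/\eta$, so $|\N\pi|$ and $|\N(\pi+h)|$ are primes of size $O(X)$. Each $\pi$ arises from at most $72|U|$ quadruples. Since $M$ can be any large multiple of $W$, Theorem \ref{main} follows.

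\section{The components of the proof}\label{comp-sec}

We first express the sum in Theorem \ref{quant} as the first moment of a measure. We then state three results: the existence of majorants, a transference inequality, and a lemma on measures. Together they give the theorem.

\subsection{The spectral measure of the primes}
For $y\in G$ and $u\in U$, let $I_i(y,u)$ be the indicator of the event that $y+a_{il}u\in B$ for all $l=1,\dots,9$. If $(x,u)$ is uniform in $\Omega$, then $x_i$ has density $d_i(y):=\kappa^{-1}\E_uI_i(y,u)$ on $G$. Put
$$\delta:=1/\log w,\qquad D_i:=d_i+\delta.$$
The term $\delta$ is there only to keep $D_i$ away from zero.

On the space of $9$-tuples $\gb=(g_1,\dots,g_9)$ of real functions on $B$, define an inner product and an operator by
\begin{align}
\langle\gb,\gb'\rangle&:=\sum_i\E_{y\in G}D_i(y)g_i(y)g_i'(y),\notag\\
(A\gb)_i(y)&:=\frac1{\kappa D_i(y)}\sum_{j\ne i}\E_{u\in U}I_i(y,u)\,g_j(y+a_{ij}u).\label{adef}
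\end{align}
Then
\begin{equation}\label{form}
\langle\gb,A\gb'\rangle=\sum_{i\ne j}\E_\Omega\,g_i(x_i)g_j'(x_j),
\end{equation}
so $A$ is self-adjoint. Let $\ff:=(f,\dots,f)$ and $\one:=(1_B,\dots,1_B)$. Let $\mu$ and $\sigma$ be their spectral measures, so that $\int p\,d\mu=\langle\ff,p(A)\ff\rangle$ for all polynomials $p$. The sum in Theorem \ref{quant} equals $\int\lambda\,d\mu(\lambda)$.

\begin{lemma}[Location of the spectrum]\label{spec}
The measure $\mu$ is supported in $[-1,8]$, and $\mu\ge\sigma$. Moreover $\langle\ff,\one\rangle=\langle\one,\one\rangle\in[9,9+9\delta]$ and $\int\lambda\,d\sigma=72$.
\end{lemma}

\begin{proof}
Let $S:=\sum_i\E_\Omega g_i(x_i)^2$, so that $S\le\langle\gb,\gb\rangle$. By \eqref{form},
$$S+\langle\gb,A\gb\rangle=\E_\Omega\Bigl(\sum_ig_i(x_i)\Bigr)^2\in[0,9S].$$
Hence the spectrum of $A$ lies in $[-1,8]$. The functions $I_i(\cdot,u)$ and $D_i$ are periodic modulo $W$, so the periodic tuples form an $A$-invariant subspace. It contains $\one$, and it is orthogonal to $\ff-\one$ by the normalization of $f$. Thus $\mu$ is the sum of $\sigma$ and the spectral measure of $\ff-\one$. The last two claims follow from $\E_yd_i(y)=1$ and \eqref{form}.
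\end{proof}

In particular $\int(8-\lambda)\,d\sigma\le72\delta$. So as $w\to\infty$, the measure $\sigma$ converges weakly to a mass $9$ at the point $8$, uniformly in $M$. The total mass of $\mu$ is of order $L$, so Hoffman's bound cannot be applied to $\mu$ directly.

\subsection{Pseudorandom majorants}
Let $a,a'$ be any two of the $a_{ij}$ with $i\ne j$, possibly equal. Let $u_1,u_2,\dots,v_1,v_2,\dots$ be independent and uniform in $U$. We need three indexed families of shifts.
\begin{itemize}
\item The \emph{star} consists of $au_1,au_2,au_3,au_4$.
\item The \emph{square} consists of $au_s+a'v_t$ for $s,t\in\{1,2\}$.
\item The \emph{hexagon} consists of the six \emph{vertex} shifts $au_s$, $a'v_s$ and the six \emph{edge} shifts $au_s+a'v_s$, $au_{s+1}+a'v_s$, where $s\in\Z/3\Z$.
\end{itemize}

\begin{definition}[Linear forms condition]\label{lfc}
A function $\nu:G\to[0,\infty)$ obeys the \emph{linear forms condition} for one of these families if, for all $a,a'$ and every subfamily $Y$,
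$$\E_{u_s,v_s}\ \max_{b\in\OO/W\OO}\Bigl|\E_{z\in G,\ z\equiv b\ (W)}\prod_{y\in Y}\nu(z-y)-1\Bigr|\ll w^{-1/4}+o(1).$$
\end{definition}

\begin{theorem}[Two majorants]\label{major}
There are functions $\nu_1,\nu_2$ with $f\le8.8\,\nu_1$ and $f\le26\,\nu_2$, such that $\nu_1$ obeys the linear forms condition for the square, and $\nu_2$ obeys it for the star and the hexagon.
\end{theorem}

This is proved in Sections \ref{major-sec}--\ref{lfc-sec}.

\subsection{Transference}
The next result says that polynomials vanishing at the origin behave as if $\mu$ had bounded total mass. It is deduced from Theorem \ref{major} in Section \ref{trans-sec}.

\begin{theorem}[Transference inequality]\label{trans}
Let $p$ be a fixed real polynomial with $p(0)=0$. Then
\begin{equation}\label{transeq}
\Bigl(\int p\,d\mu\Bigr)^2\le C\int p^2\,d\mu+O_p(w^{-1/25})+o(1)
\end{equation}
with $C=240$. If also $p'(0)=0$, then \eqref{transeq} holds with $C=80$.
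\end{theorem}

\subsection{The eigenvalue bound}
The last component, proved in Section \ref{hoff-sec}, involves no arithmetic.

\begin{proposition}[Hoffman bound for measures of unbounded mass]\label{hoff}
Let $\mu_k\ge\sigma_k$ be finite positive measures on $[-1,8]$, where $\sigma_k$ converges weakly to a mass $9$ at the point $8$. Suppose that for every polynomial $p\in\Q[\lambda]$ with $p(0)=0$,
$$\limsup_{k\to\infty}\Bigl[\Bigl(\int p\,d\mu_k\Bigr)^2-C\int p^2\,d\mu_k\Bigr]\le0,$$
where $C=80$ if $p'(0)=0$ and $C=240$ otherwise. Then $\liminf_k\int\lambda\,d\mu_k\ge1$.
\end{proposition}

\subsection{Proof of Theorem \ref{quant}}
Suppose the theorem fails. Then there are $w_k\to\infty$ such that, for each $k$, we have $\int\lambda\,d\mu<1/2$ for arbitrarily large $M$. Enumerate the rational polynomials vanishing at $0$. Choose one of these values $M_k$ so large that the $o(1)$ term in \eqref{transeq} is at most $1/k$ for the first $k$ polynomials. By Lemma \ref{spec} and Theorem \ref{trans}, the resulting measures satisfy the hypotheses of Proposition \ref{hoff}. This contradicts $\int\lambda\,d\mu_k<1/2$. \qed

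\section{Proof of the eigenvalue bound}\label{hoff-sec}

Put $m_k:=\lambda^2\mu_k$ and $t_k:=\int\lambda\,d\mu_k$, and write $|m_k|$ for the total mass of $m_k$. The choice $p=\lambda^2$ gives $|m_k|^2\le80\cdot64\,|m_k|+1$ for large $k$, so $|m_k|$ is bounded. The choice $p=\lambda$ then shows that $t_k$ is bounded. Pass to a subsequence along which $t_k\to t:=\liminf t_k$ and $m_k$ converges weakly to a measure $m$ on $[-1,8]$. Since $\mu_k\ge\sigma_k$, we have $m(\{8\})\ge9\cdot64$.

For a real polynomial $\psi$, define
$$\Phi(\psi):=\lim_k\int\lambda\psi\,d\mu_k=t\,\psi(0)+\int\frac{\psi(\lambda)-\psi(0)}\lambda\,dm.$$
The hypothesis gives
\begin{equation}\label{phibound}
\Phi(\psi)^2\le240\int\psi^2\,dm,
\end{equation}
with $80$ in place of $240$ if $\psi(0)=0$. This holds first for rational coefficients, and then for real coefficients by continuity.

By \eqref{phibound} and the Riesz representation theorem, there is $g\in L^2(m)$ with $\Phi(\psi)=\int\psi g\,dm$ for all $\psi$. Taking $\psi=\lambda q$ gives $\int q\,dm=\int q\lambda g\,dm$ for every polynomial $q$. Hence $\lambda g=1$ almost everywhere with respect to $m$. So $m(\{0\})=0$, and $\mu_\infty:=\lambda^{-2}m=g^2m$ is a finite measure with no atom at $0$. Taking $\psi=1$ gives
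\begin{equation}\label{moment}
t=\int\lambda\,d\mu_\infty.
\end{equation}

The sharper form of \eqref{phibound}, applied to $\psi=\lambda q$, says that
$$\Bigl(\int F\,d\mu_\infty\Bigr)^2\le80\int F^2\,d\mu_\infty$$
for all $F=\lambda^2q$. These functions are dense in $L^2(\mu_\infty)$, because $\mu_\infty$ has no atom at $0$. So the inequality holds for $F=1$, and $\mu_\infty$ has total mass at most $80$.

At least $9$ of this mass sits at the point $8$. The remainder, which is at most $71$, lies in $[-1,8]$. By \eqref{moment}, $t\ge72-71=1$. \qed

\section{Proof of the transference inequality}\label{trans-sec}

We treat the two cases of Theorem \ref{trans} together, with the following choices:
\begin{align*}
&\text{if }p'(0)=0:&&\nu:=\nu_1,&&H:=1,&&\ell:=2,&&C':=8.8;\\
&\text{in general}:&&\nu:=\nu_2,&&H:=1+\nu_2,&&\ell:=3,&&C':=26.
\end{align*}
Implied constants in this section may depend on $p$.

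\subsection{Reduction to a correlation with $\nu-1$}
Write $p(\lambda)=\lambda(p'(0)+\lambda q(\lambda))$, and put
$$\gb:=p'(0)\ff+q(A)A\ff,\qquad(F_1,\dots,F_9):=A\gb=p(A)\ff.$$
By Cauchy--Schwarz, Lemma \ref{spec}, and the bound $f\le C'\nu$,
$$\Bigl(\int p\,d\mu\Bigr)^2=\Bigl(\sum_i\E_yD_ifF_i\Bigr)^2\le(9+9\delta)\,C'\sum_i\E_yD_i\,\nu F_i^2.$$
Since $\delta\le1/100$, the constant $(9+9\delta)C'$ is at most $80$ in the first case and at most $240$ in the second. Also $\sum_i\E_yD_iF_i^2=\int p^2\,d\mu$. So it suffices to show that $\E_yD_i(\nu-1)F_i^2\ll w^{-1/25}+o(1)$ for each $i$.

Expand both copies of $F_i$ using \eqref{adef}. We obtain $64$ terms of the form
\begin{equation}\label{Jdef}
J:=\E_{y\in G}\E_{u,v\in U}\,\gamma(y,u,v)\,(\nu(y)-1)\,g_j(y+au)\,g_{j'}(y+a'v),
\end{equation}
where $a=a_{ij}$, $a'=a_{ij'}$, and
$$\gamma(y,u,v):=\frac{I_i(y,u)I_i(y,v)}{\kappa^2D_i(y)}.$$
We shall use only that $\gamma$ is periodic in $y$ modulo $W$ and that $0\le\gamma\le(\log w)^{O(1)}$, the latter by \eqref{kappa}.

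\subsection{Separating the two shifts}
Substitute $z=y+au+a'v$ in \eqref{Jdef}. The last two factors become $g_j(z-a'v)$ and $g_{j'}(z-au)$, each of which involves only one of $u$ and $v$. Define a kernel on $U\times U$ by
$$Q_z(u,v):=\gamma(z-au-a'v,u,v)\,\bigl(\nu(z-au-a'v)-1\bigr)\sqrt{H(z-au)H(z-a'v)}.$$
Let $\|Q_z\|$ be its operator norm on $L^2(U)$, where $U$ carries the uniform probability measure. Put
$$T(z):=\E_v\frac{g_j^2}H(z-a'v),\qquad T'(z):=\E_u\frac{g_{j'}^2}H(z-au).$$
By H\"older's inequality,
\begin{equation}\label{Jbound}
|J|\le\E_z\|Q_z\|\sqrt{T(z)T'(z)}\le\bigl(\E_z\|Q_z\|^{2\ell}\bigr)^{1/2\ell}\,\|T\|_2^{1/2}\|T'\|_2^{1/2}.
\end{equation}

\subsection{The factors $T$ and $T'$}
The linear forms condition for the star gives
\begin{equation}\label{star}
\bigl\|\E_u\,\nu_2(\cdot-a_{kl}u)\bigr\|_4\ll1\qquad(k\neq l).
\end{equation}
Recall that $a_{lk}=-a_{kl}$. By \eqref{adef}, \eqref{star} and $f\le26\nu_2$, each component of $A\ff$ has $L^4$ norm at most $(\log w)^{O(1)}$. By \eqref{adef} again, each further application of $A$ multiplies such a bound by at most $(\log w)^{O(1)}$. Hence $g_j=p'(0)f+\tilde g_j$ with $\|\tilde g_j\|_4\ll(\log w)^{O(1)}$.

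In the first case $p'(0)=0$. In the second case $f^2/H\ll\nu_2$. So in both cases $g_j^2/H\ll\nu_2+\tilde g_j^2$, and \eqref{star} gives
\begin{equation}\label{Tbound}
\|T\|_2,\ \|T'\|_2\ll(\log w)^{O(1)}.
\end{equation}

\subsection{The trace}
With indices taken modulo $\ell$,
$$\|Q_z\|^{2\ell}\le\operatorname{tr}(Q_zQ_z^*)^\ell=\E_{u_s,v_s}\prod_{s=1}^\ell Q_z(u_s,v_s)\,Q_z(u_{s+1},v_s).$$
Fix the units $u_s,v_s$, and average over $z$ in one residue class modulo $W$. The factors $\gamma$ are then constant. What remains is the average of
$$\prod_{s=1}^\ell(\nu-1)(z-au_s-a'v_s)\,(\nu-1)(z-au_{s+1}-a'v_s)\,H(z-au_s)\,H(z-a'v_s).$$
This expands into $O(1)$ terms $\pm\prod_{y\in Y}\nu(z-y)$. Here $Y$ is a subfamily of the square when $\ell=2$, and of the hexagon when $\ell=3$. The signs sum to zero. Hence the linear forms condition gives
$$\E_z\|Q_z\|^{2\ell}\ll(\log w)^{O(1)}w^{-1/4}+o(1).$$
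Together with \eqref{Jbound} and \eqref{Tbound}, this yields
$$J\ll(\log w)^{O(1)}w^{-1/24}+o(1)\ll w^{-1/25}+o(1).$$
Theorem \ref{trans} follows. \qed

\section{Majorants for the prime elements}\label{major-sec}

It remains to prove Theorem \ref{major}. We use smoothly truncated divisor sums as in \cite{gt-linear}; for their use in number fields, see \cite{kmmsy}.

Fix a smooth function $\chi:\R\to\R$ supported in $[-1,1]$ such that
$$\int_0^1\chi'(x)^2\,dx=1,\qquad\chi(0)^2\ge0.97.$$
One obtains such a function by smoothing $\max(1-|x|,0)$ and normalizing. For $0<\theta<1/2$ put $R:=X^\theta$. For non-zero $y$ in the box, define
\begin{equation}\label{nudef}
\nu^{(\theta)}(y):=r_W\log R\,\Biggl(\sum_{\dd\mid y,\ (\dd,W)=1}\mu_K(\dd)\,\chi\Bigl(\frac{\log\N\dd}{\log R}\Bigr)\Biggr)^2,
\end{equation}
where $\mu_K$ is the M\"obius function on ideals. Put $\nu^{(\theta)}(0):=0$. We take
$$\nu_1:=\nu^{(2/17)},\qquad\nu_2:=\nu^{(1/25)}.$$

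If $y\in P$, then only $\dd=(1)$ contributes to \eqref{nudef}, so $\nu^{(\theta)}(y)=\theta\chi(0)^2r_WL$. Since $8.5/0.97<8.8$ and $25/0.97<26$, the pointwise bounds in Theorem \ref{major} follow from \eqref{fsize} for large $M$.

The square has $4$ shifts and the hexagon has $12$. In every case, then, a family of $t$ shifts is paired with a value of $\theta$ for which $2t\theta<1$.

\begin{remark}
For the square this condition reads $1/\theta>8$. This is why we need nine exceptional elements.
\end{remark}

\section{The basic correlation estimate}\label{corr-sec}

Part (i) of the following proposition is a number field version of the linear case of \cite[Proposition 10.1]{tz}. Bounds like part (ii) appear in \cite{tz-narrow,shao}. We include a proof, since the range of $\theta$ matters here.

\begin{proposition}[Correlation estimate]\label{corr}
Fix $t\ge1$ and $\theta>0$ with $2t\theta<1$. Let $y_1,\dots,y_t\in\OO$ satisfy $|y_j|\ll M^{1/2}$, and suppose they take $s$ distinct values. Let $\Delta$ be the product of the non-zero differences $y_j-y_{j'}$ with $j<j'$, and put
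$$\beta:=\sum_{\pp\mid\Delta,\ \pp\nmid W}\frac1{\N\pp},\qquad\Sigma:=\E_{z\equiv b\ (W)}\prod_{j=1}^t\nu^{(\theta)}(z-y_j).$$
Then the following hold, uniformly in $b$ and the $y_j$.
\begin{itemize}
\item[(i)] If $s=t$, then $\Sigma=1+O\bigl(w^{-1}+e^{C_1\beta}-1\bigr)+o(1)$, where $C_1=O(1)$.
\item[(ii)] In all cases, $\Sigma\ll_wL^{t-s+1/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
The divisor bound gives $\nu^{(\theta)}\le X^{o(1)}$. So, with error $o(1)$, we may restrict $z$ to the sub-box of points at distance at least $M^{2/3}$ from the boundary. The points $z-y_j$ are then non-zero elements of the box.

Expand \eqref{nudef} as a sum over squarefree ideals $\dd_j,\dd_j'$ of norm at most $R$. Let $\mathfrak e$ be the least common multiple of all of them, so that $\N\mathfrak e\le X^{2t\theta}$. The conditions on $z$ define either the empty set or a coset of $W\mathfrak e$. By Lemma \ref{lattice}, the proportion of admitted $z$ equals the product of the local densities, up to an error $O_w(X^{-(1-2t\theta)/n}/\N\mathfrak e)$. The sum of $1/\N\mathfrak e$ over all $\dd_j,\dd_j'$ is $L^{O(1)}$, so these errors contribute $o(1)$.

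Write $e^x\chi(x)=\int\psi(\xi)e^{-ix\xi}\,d\xi$, where $\psi$ is a Schwartz function. Put $z_j:=(1+i\xi_j)/\log R$ and $z_j':=(1+i\xi_j')/\log R$. Then
\begin{equation}\label{euler}
\Sigma=(r_W\log R)^t\int_{\R^{2t}}\prod_{\pp\nmid W}E_\pp\ \prod_{j=1}^t\psi(\xi_j)\psi(\xi_j')\,d\xi_j\,d\xi_j'+o(1).
\end{equation}
To describe $E_\pp$, let $q:=\N\pp$ and $e_j:=(1-q^{-z_j})(1-q^{-z_j'})$. Partition $\{1,\dots,t\}$ into blocks $S$ according to the class of $y_j$ modulo $\pp$. Then
\begin{equation}\label{local}
E_\pp=1+\frac1q\sum_S\Bigl(\prod_{j\in S}e_j-1\Bigr).
\end{equation}
In particular $E_\pp=1+O(q^{-1-1/\log R})$. This justifies the interchange of summation and integration, and gives $\prod_\pp|E_\pp|\le L^{O(1)}$. Let $\Xi:=1+\max_j(|\xi_j|+|\xi_j'|)$. By the decay of $\psi$, the region $\Xi>L^{1/2}$ contributes $o(1)$ to \eqref{euler}, and we discard it.

For (i), compare $E_\pp$ with
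$$E_\pp^0:=\prod_{j=1}^t\frac{(1-q^{-1-z_j})(1-q^{-1-z_j'})}{1-q^{-1-z_j-z_j'}}.$$
If $\pp\nmid\Delta$, all blocks are singletons, and $E_\pp/E_\pp^0=1+O(q^{-2})$. For every $\pp$ this ratio is $1+O(1/q)$. Since $\N\pp>w$ whenever $\pp\nmid W$, we get
$$\prod_{\pp\nmid W}E_\pp=\bigl(1+O(w^{-1}+e^{C_1\beta}-1)\bigr)\prod_{j=1}^t\frac{\zeta_W(1+z_j+z_j')}{\zeta_W(1+z_j)\,\zeta_W(1+z_j')}.$$
As $\zeta_W(1+z)=(1+o(1))r_W/z$ for $|z|\ll L^{-1/2}$, the $j$-th factor on the right is
$$\frac{1+o(1)}{r_W\log R}\cdot\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.$$
Part (i) now follows from the decay of $\psi$ and the identity
$$\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,\psi(\xi)\psi(\xi')\,d\xi\,d\xi'=\int_0^\infty\chi'(x)^2\,dx=1.$$

For (ii), let $Z:=R^{1/\Xi}$. We have $|e_j|\le4$, and $e_j\ll\log q/\log Z$ when $q\le Z$. There are $s$ blocks when $\pp\nmid\Delta$. So for $q\le Z$, \eqref{local} gives
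$$|E_\pp|\le\exp\Bigl(-\frac sq+O\Bigl(\frac{\log q}{q\log Z}\Bigr)+O\Bigl(\frac{1_{\pp\mid\Delta}}q\Bigr)\Bigr).$$
By \eqref{mertens}, the product over these primes is $\ll_we^{O(\beta)}(\log Z)^{-s}$. The product over $q>Z$ of the factors $1+O(q^{-1-1/\log R})$ is $\ll\Xi^{O(1)}$. Hence
$$\prod_{\pp\nmid W}|E_\pp|\ll_we^{O(\beta)}\,\Xi^{O(1)}L^{-s}.$$
Finally, $\Delta$ has $O(L)$ prime factors, so $e^{O(\beta)}\le(\log L)^{O(1)}$. Inserting these bounds in \eqref{euler} proves (ii).
\end{proof}

\section{The linear forms condition}\label{lfc-sec}

We now average Proposition \ref{corr} over the units. Fix one of the three families. Its members are linear forms, with coefficients $0$ and $1$, in the variables $au_s$ and $a'v_s$. These variables are independent, and each is uniform on a set of size $|U|$. We separate the choices of units for which the shifts are all distinct from those for which they are not.

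\subsection{Distinct shifts}
By Proposition \ref{corr}(i), it suffices to show that
\begin{equation}\label{betagoal}
\E_{u_s,v_s}\,1_{\text{shifts distinct}}\,(e^{C_1\beta}-1)\ll w^{-1/4}+o(1).
\end{equation}
Here $\beta$ and $\Delta$ may be taken for the whole family, since passing to a subfamily only decreases $\beta$. By Lemma \ref{explog},
$$e^{C_1\beta}-1\ll\sum_{\pp\mid\Delta,\ \pp\nmid W}\frac{(\log\N\pp)^{C_1}}{\N\pp}.$$
Since $\Delta$ has $O(L)$ prime factors, those with $\N\pp>L^2$ contribute $o(1)$.

Let $\pp\nmid W$, and let $\operatorname{ord}(\pp)$ be the order of $\varepsilon_1$ modulo $\pp$. The difference of two of our forms involves some variable with coefficient $\pm1$, and $a,a'$ are invertible modulo $\pp$. Fix everything except the exponent of $\varepsilon_1$ in that variable. Then $\pp$ divides the difference for at most one class of this exponent modulo $\operatorname{ord}(\pp)$. So $\pp$ divides some difference with probability $O(1/\operatorname{ord}(\pp)+1/L)$.

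The term $1/L$ contributes $o(1)$ when summed over $\N\pp\le L^2$. The other term contributes $O(w^{-1/4})$ by Lemma \ref{romanoff}. This proves \eqref{betagoal}.

\subsection{Coincident shifts}
We compare the cost of a coincidence with its probability, following \cite{shao}. Given the units, let $V$ be the rational span of the differences of those pairs of forms that take equal values. Let $r:=\dim V\ge1$. Two forms take equal values exactly when they are congruent modulo $V$.

There are $O(1)$ possibilities for $V$. Each occurs with probability at most $|U|^{-r}\ll L^{-3r}$, because on $V$'s common zero set $r$ of the variables are determined by the others.

\begin{lemma}[Counting coincidences]\label{coin}
If the family has $t$ members taking $s$ distinct values, then $t-s\le3r-1$.
\end{lemma}

\begin{proof}
A collection of forms spanning a space of dimension $e$ lies in at least $e-r$ classes modulo $V$. For the star, $e=4$, so $t-s\le r$. For the square, $e=3$, so $t-s\le r+1$. Both bounds are at most $3r-1$.

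In the hexagon, the vertex shifts are congruent to $a$ or $a'$ modulo $\qq$, and the edge shifts are congruent to $a+a'$. As $\qq\nmid aa'$, no vertex shift equals an edge shift. The vertex forms span a space of dimension $6$, and the edge forms span one of dimension $5$. Hence $s\ge(6-r)+(5-r)$, that is, $t-s\le2r+1$. This suffices when $r\ge2$.

Let $r=1$. If the vertex shifts are distinct, then $s\ge6+4$. Otherwise $V$ is spanned by the difference of two vertex forms. Identifying two vertices of a hexagon identifies at most one pair of its edges, so $s\ge5+5$. In both cases $t-s\le2$.
\end{proof}

The quantity $t-s$ does not increase on passing to a subfamily. By Proposition \ref{corr}(ii) and Lemma \ref{coin}, the choices of units with a given $V$ therefore contribute
$$\ll_wL^{-3r}\cdot L^{3r-1+1/2}=o(1)$$
to the average in Definition \ref{lfc}. This completes the proof of Theorem \ref{major}, and with it the proof of Theorem \ref{main}. \qed

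\begin{remark}
Apart from the bound $|U|\asymp L^3$ just used, the argument needs only one unit of infinite order. With unit rank $2$ we would have $|U|\asymp L^2$, and a single coincidence $u_1=u_2$ would cost as much as it saves.
\end{remark}

\appendix

\section{Exceptional sets}\label{exc-sec}

Here we verify the hypotheses of Theorem \ref{main} for the fields in Corollary \ref{cor}. Large exceptional sets in the quartic field below are known from the study of Euclidean fields \cite{lenstra,lm}. We give one explicitly.

Let $\tau^2=\tau+1$ and $\alpha^2=\tau\alpha+1$. Then $\tau=\alpha-\alpha^{-1}$, and $\alpha^4-\alpha^3-3\alpha^2+\alpha+1=0$. The element $(2\alpha-\tau)^2=\tau+5$ of $\Q(\tau)$ is totally positive and has norm $29$. So $K=\Q(\alpha)$ is a totally real quartic field, of discriminant $5^2\cdot29=725$ and unit rank $3$.

For $a\in\Z[\tau]$, the norm of $\alpha+a$ to $\Q(\tau)$ is $a^2+\tau a-1$. Thus $\alpha+a$ is a unit for each of the following values of $a$:
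$$\begin{array}{c|cccccccc}
a&0&-1&-2&-\tau&1-\tau&-1-\tau&-2\tau&1-2\tau\\\hline
a^2+\tau a-1&-1&-\tau&-\tau^{-3}&-1&-\tau&\tau&\tau^3&\tau^{-2}
\end{array}$$
Consider the nine elements of
\begin{align*}
S_0&=\{0,\ 1,\ \tau\},&S_1&=\{\alpha-1,\ \alpha-\tau,\ \alpha+1-\tau\},\\
S_2&=\{\tau(\alpha-1),\ \tau(\alpha-\tau)\},&S_3&=\{\tau^2(\alpha-\tau)\}.
\end{align*}
Differences within one $S_i$ are powers of $\tau$, up to sign. Every other difference is a unit of $\Z[\tau]$ times $\alpha+a$, with $a$ as follows:
$$\begin{array}{c|c|l}
&\text{unit}&\text{values of }a\\\hline
S_1-S_0&1&-1,\ -2,\ -1-\tau;\ \ -\tau,\ -1-\tau,\ -2\tau;\ \ 1-\tau,\ -\tau,\ 1-2\tau\\
S_2-S_0&\tau&-1,\ -\tau,\ -2;\ \ -\tau,\ 1-2\tau,\ -1-\tau\\
S_2-S_1&\tau^{-1}&-1,\ 0,\ -\tau;\ \ -1-\tau,\ -\tau,\ -2\tau\\
S_3-S_0&\tau^2&-\tau,\ -2,\ 1-2\tau\\
S_3-S_1&\tau&-2,\ -\tau,\ 1-2\tau\\
S_3-S_2&1&-1-\tau,\ -\tau
\end{array}$$
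All these values appear in the first table, so the set is exceptional.

Suppose that $K$ had a prime of norm $9$. The prime $3$ is inert in $\Q(\tau)$, so $\tau+5$ would be a square in $\Z[\tau]/3$. Its norm $29$ would then be a square modulo $3$, which is false. Hence every prime of $K$ has norm greater than $9$, and every non-zero $h$ is allowed. The same is then true in every finite extension of $K$.

Finally, let $\zeta$ be a primitive $p$-th root of unity, where $p\ge11$ is prime. The $p$ elements $(\zeta^j-1)/(\zeta-1)$ with $0\le j<p$ form an exceptional set. So all primes of $\Q(\zeta)$ have norm at least $11$. The unit rank is $(p-3)/2\ge4$.

\section{Prime ideals and prime elements}

We collect the standard facts used above. Mertens' estimates in $K$ state that, for $Z\ge2$,
\begin{equation}\label{mertens}
\sum_{\N\pp\le Z}\frac1{\N\pp}=\log\log Z+O(1),\qquad\sum_{\N\pp\le Z}\frac{\log\N\pp}{\N\pp}\ll\log Z.
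\end{equation}
They also give $\sum_{\N\pp>Z}\N\pp^{-1-1/\log Z}\ll1$.

The only deeper input is the prime number theorem for elements, with a fixed modulus. It is due to Hecke and Mitsui \cite{mitsui}; see \cite{kai} for a version for general convex bodies.

\begin{theorem}[Prime elements in a box]\label{pnt}
Fix $W$ and a residue class modulo $W$ that is coprime to $W$. Among the elements of this class with coordinates in $[0,M)$, the proportion that are prime is $(1+o(1))/(r_W\log M^n)$ as $M\to\infty$.
\end{theorem}

There are $O(X^{1/2})$ prime ideals of norm $O(X)$ whose norm is composite or at most $X^{1/2}$. Each has $L^{O(1)}$ generators in the box. So the same asymptotic holds for the set $P$ of Section \ref{not-sec}.

\begin{lemma}[Cosets of ideals]\label{lattice}
Let $\mathfrak a$ be a non-zero ideal with $\N\mathfrak a\le X$. In a coordinate box with sides of length $\asymp M$, each coset of $\mathfrak a$ has density $\N\mathfrak a^{-1}\bigl(1+O((\N\mathfrak a/X)^{1/n})\bigr)$.
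\end{lemma}

\begin{proof}
Every non-zero $x\in\mathfrak a$ satisfies $|x|^n\gg|\N x|\ge\N\mathfrak a$, and $\mathfrak a$ has index $\N\mathfrak a$ in $\OO$. By Minkowski's second theorem, $\mathfrak a$ has a fundamental domain of diameter $O(\N\mathfrak a^{1/n})$. Tile space by its translates, and bound those that meet the boundary of the box.
\end{proof}

The next inequality is the analogue for prime ideals of \cite[Lemma E.1]{tz}.

\begin{lemma}[Linearizing an exponential]\label{explog}
For any finite set $S$ of prime ideals and any $C>0$,
$$\exp\Bigl(C\sum_{\pp\in S}\frac1{\N\pp}\Bigr)-1\ll_C\sum_{\pp\in S}\frac{(\log\N\pp)^C}{\N\pp}.$$
\end{lemma}

\begin{proof}
Order $S$ by norm and telescope. The term belonging to $\pp$ is at most
$$(e^{C/\N\pp}-1)\exp\Bigl(C\sum_{\N\pp'\le\N\pp}\frac1{\N\pp'}\Bigr).$$
Now apply \eqref{mertens}.
\end{proof}

The last lemma is a form of an estimate of Romanoff \cite{romanoff}.

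\begin{lemma}[Orders of a unit]\label{romanoff}
Let $\varepsilon$ be a unit of infinite order, and let $\operatorname{ord}(\pp)$ be its order modulo $\pp$. For any $C>0$,
$$\sum_{\N\pp>w}\frac{(\log\N\pp)^C}{\N\pp\,\operatorname{ord}(\pp)}\ll_{C,\varepsilon}w^{-1/4}.$$
\end{lemma}

\begin{proof}
The primes with $\operatorname{ord}(\pp)\le D$ divide the non-zero element $\prod_{d\le D}(\varepsilon^d-1)$, whose norm is at most $e^{O(D^2)}$ in absolute value. So there are $O(D^2)$ of them. Among the $O(Z)$ primes with $Z<\N\pp\le2Z$, all but $O(Z^{2/3})$ therefore have order exceeding $Z^{1/3}$. This range contributes $O((\log Z)^CZ^{-1/3})$. Sum over $Z=2^kw$ for $k\ge0$.
\end{proof}

\end{document}
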